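\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{mainstar}{Main Theorem*}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title[Global solutions of the fully nonlinear obstacle problem]{Classification of global solutions of the fully nonlinear obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
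We classify the global solutions of the obstacle problem for every convex, uniformly elliptic operator of class $C^1$, in every dimension. Apart from polynomials and half-space solutions, they are determined up to translation and dilation by their blow-down and by the recession cone of their coincidence set, and we identify the pairs that occur. The proof uses neither Newtonian potentials nor explicit solutions. We also show that the classification fails for a non-differentiable Bellman operator in three dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A free boundary problem asks for a function together with the region in which it solves a given equation. A basic example is the \emph{obstacle problem}
\begin{equation}\label{eq:op}
F(D^2u)=\chi_{\{u>0\}},\qquad u\ge0 .
\end{equation}
For the Laplacian it describes a membrane resting on an obstacle, or a time slice of a Hele-Shaw flow. For convex $F$ it is the dynamic programming equation for optimally stopping a controlled diffusion. We always assume that
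\begin{equation}\label{eq:F}
F\text{ is convex},\quad F(0)=0,\quad \Lambda^{-1}\tr P\le F(M+P)-F(M)\le\Lambda\tr P\quad\text{for }P\ge0 .
\end{equation}
The free boundary $\partial\{u>0\}$ consists of regular and singular points. The regular points were studied by L.~Caffarelli \cite{C77} for the Laplacian and by K.-A.~Lee \cite{Lee} for nonlinear operators. For $F\in C^1$ the singular set was analysed by O.~Savin and H.~Yu \cite{SY}. To see how the regular part degenerates near a singular point, one has to rescale around moving centers. The resulting limits solve \eqref{eq:op} in all of $\R^N$ and need not be homogeneous.

\subsection{Global solutions of the obstacle problem}

Solutions of \eqref{eq:op} in $\R^N$ are called \emph{global}. For the Laplacian their classification took ninety years. Bounded coincidence sets $\{u=0\}$ with interior points are ellipsoids, by work of P.~Dive \cite{Dive}, E.~DiBenedetto and A.~Friedman \cite{DF}, and A.~Friedman and M.~Sakai \cite{FrS}. The planar case was settled by M.~Sakai \cite{Sakai}. H.~Shahgholian conjectured that the only further examples are half-spaces, paraboloids, and cylinders over ellipsoids or paraboloids. S.~Eberle, H.~Shahgholian and G.~S.~Weiss \cite{ESW} proved this under a restriction on the dimension, which S.~Eberle, A.~Figalli and G.~S.~Weiss \cite{EFW} removed. Both proofs expand the solution by means of a Newtonian potential and compare it with a paraboloid solution. See \cite{ESWS} for recent work on perturbed global solutions.

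For nonlinear $F$ there is no representation by potentials, and there are no explicit candidates to compare with. S.~Eberle and H.~Yu \cite{EY} characterized, for smooth operators, the solutions with \emph{compact} coincidence set by their asymptotic polynomials. To our knowledge, unbounded coincidence sets have not been classified in the nonlinear setting. This leaves the following question.
\begin{center}
\emph{Does the rigidity of global solutions come from the potential theory of quadrics,\\ or does it belong to the obstacle problem itself?}
\end{center}

To state the answer, let $\cP$ be the set of homogeneous quadratic polynomials $p\ge0$ with $F(D^2p)=1$, and let $\cN(p):=\{p=0\}$. Coincidence sets of global solutions are convex. The \emph{recession cone} of a closed convex set $\cC\ne\emptyset$ is $\{h:\cC+h\subset\cC\}$. We call $u$ and $v$ \emph{equivalent} if $v(x)=\rho^2u((x-y)/\rho)$ for some $y\in\R^N$ and $\rho>0$.

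\begin{main}
Let $N\ge1$ and let $F\in C^1$ satisfy \eqref{eq:F}. Let $u\not\equiv0$ be a global solution whose coincidence set has non-empty interior and is not a half-space. Then:
\begin{enumerate}[(i)]
\item The blow-down $p(x):=\lim_{R\to\infty}u(Rx)/R^2$ exists and belongs to $\cP$.
\item The recession cone $\cK$ of $\{u=0\}$ is either $\cN(p)$, or a half-space $\{h\in\cN(p):h\cdot e\ge0\}$ with $e\in\cN(p)\setminus\{0\}$.
\item The pair $(p,\cK)$ determines $u$ among such solutions up to equivalence.
\item Every pair $(p,\cK)$ as in {\rm(i)} and {\rm(ii)} comes from such a solution.
\end{enumerate}
\end{main}

The solutions excluded in the statement are zero, quadratic polynomials, and the half-space solutions $c(x\cdot e-t)_+^2$, so the list is complete. The two alternatives in (ii) are the nonlinear counterparts of cylinders over ellipsoids and cylinders over paraboloids. For the Laplacian the theorem is the result of \cite{EFW}, of which we obtain a short new proof (see Appendix \ref{app}).

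Parts (i) and (ii) suggest that convexity alone might suffice. Our second result shows that the differentiability of $F$ cannot be dropped.

\begin{thm}\label{thm:exotic}
For a symmetric $3\times3$ matrix $M$ let $\lambda_+\ge\lambda_-$ be the eigenvalues of its upper left $2\times2$ block, and let
\[
F(M):=\lambda_++\tfrac1{10}\lambda_-+M_{33}.
\]
Then $F$ satisfies \eqref{eq:F}, and there are two non-equivalent global solutions with the same blow-down whose coincidence sets have non-empty interior and recession cone $[0,\infty)e^3$.
\end{thm}

We do not classify the global solutions for non-differentiable operators.

\subsection{Structure of the proofs}

Instead of comparing $u$ with a model, we study the space of \emph{all} solutions with blow-down $p$. If $D^2p$ has rank at least two, this space is parametrized near $p$ by a ball in the $(N+1)$-dimensional space of affine functions. The group of translations and dilations also has dimension $N+1$. Hence its free orbits are open, and they can be counted by connectedness. No term in the expansion of $u-p$ has to be identified, so the logarithmic terms which make $N=3$ critical in \cite{ESW,EFW} play no role.

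In section \ref{sec:known} we remove the cylindrical directions. In section \ref{sec:diff} we linearize around $p$ by compactness, as is done at singular points in \cite{SY}. In section \ref{sec:rate} we combine this with the convexity of $u$ to prove that $u-p=O(|x|^{5/3})$. In section \ref{sec:nodal} we bound the number of nodal domains of a difference of solutions and deduce (ii). The idea of ordering two solutions by the Alt--Caffarelli--Friedman formula is taken from \cite{EFW}; here the formula is applied only to blow-down limits. The parametrization is constructed in section \ref{sec:param}, in the spirit of the perturbation theory of minimal cones \cite{CHS}. In section \ref{sec:proof} we count the orbits and treat the remaining planar case.

Theorem \ref{thm:exotic} is proved in section \ref{sec:exotic}. At a corner of $F$ the linearized operator at infinity need not have constant coefficients, and it can have more slowly growing solutions than the symmetries account for.

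\section{Notation}

We write $B_r$ for the open ball of radius $r$ centered at $0$, $e^1,\dots,e^N$ for the standard basis, and $A:M=\tr(AM)$. For a constant positive definite matrix $A$, a function is \emph{$A$-harmonic} if $A:D^2w=0$, and $A$-subharmonic if $A:D^2w\ge0$. A linear change of variables reduces these notions to the usual ones. A \emph{Pucci subsolution} is a continuous viscosity subsolution of the maximal Pucci operator with ellipticity constants $\Lambda^{-1},\Lambda$. A \emph{nodal domain} of $w$ is a connected component of $\{w\ne0\}$.

Solutions of \eqref{eq:op} belong to $W^{2,N}_{\rm loc}$ and satisfy the equation almost everywhere. We put $\cC:=\{u=0\}$ and denote its recession cone by $\cK$. The set $\cP$ is compact and its elements are global solutions. For $F\in C^1$ and $p\in\cP$ let $A_p:=DF(D^2p)$.

\begin{defn}[Excess]
For a global solution $u$ and $R>0$ let
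\[
E(u,R):=\min_{p\in\cP}\ R^{-2}\sup_{B_R}|u-p| .
\]
\end{defn}

\begin{defn}[Translations and dilations]
For $g=(y,\rho)\in G:=\R^N\times(0,\infty)$ let $(g\cdot u)(x):=\rho^2u((x-y)/\rho)$. The \emph{orbit} of $u$ is its equivalence class $G\cdot u$.
\end{defn}

\section{Known results and reduction to the non-cylindrical case}\label{sec:known}

\subsection{Known results}

We use the standard theory of uniformly elliptic equations \cite{CC,GT}: the Alexandrov--Bakelman--Pucci (ABP) estimate, the weak Harnack inequality, the local maximum principle, interior and boundary H\"older estimates, and the Evans--Krylov theorem. The following facts need only \eqref{eq:F}.

\begin{prop}[Known properties]\label{prop:known}\mbox{}
\begin{enumerate}[(i)]
\item Problem \eqref{eq:op} has a unique solution in a ball for continuous non-negative boundary values, and the comparison principle holds. Locally bounded families of solutions are locally bounded in $C^{1,1}$, and their limits are solutions.
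\item Global solutions have bounded second derivatives and are convex.
\item If the coincidence set of a global solution has non-empty interior, its boundary is of class $C^1$. Otherwise the solution is a quadratic polynomial.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), the bound in (ii), and the $C^1$ regularity of the free boundary at points where $\cC$ has positive density, see \cite{Lee,FS} and \cite[Section 2]{SY}. If $|\cC|=0$, then $F(D^2u)=1$ in $\R^N$, and the Evans--Krylov estimate on large balls shows that $u$ is a quadratic polynomial.

We recall the argument for convexity when $\cC\neq\emptyset$. Suppose that $\inf_{\{u>0\}}\partial_{ee}u=-m<0$. Rescale around a minimizing sequence by its distance to $\cC$. In the limit we obtain a global solution $v$ which is $C^2$ near $0$, with $\partial_{ee}v\ge-m=\partial_{ee}v(0)$. In particular $v(0)>0$. As $F$ is convex, $-\partial_{ee}v$ is a Pucci subsolution in $\{v>0\}$, so it is constant in the component of $0$. Then $v(te)$ reaches zero with non-zero slope, which is impossible.
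\end{proof}

\begin{lem}\label{lem:thin}
If $u$ is as in the Main Theorem, then $E(u,R)\to0$ as $R\to\infty$.
\end{lem}

\begin{proof}
Let $v$ be a subsequential limit of $u(R\,\cdot)/R^2$. Since $\cC/R\to\cK$, the solution $v$ vanishes on $\cK$ and satisfies $F(D^2v)=1$ outside $\cK$. If $\cK$ had interior points, the convex set $\{v=0\}$ would equal $\cK$. This cone would have $C^1$ boundary, so it would be a half-space or $\R^N$, and so would $\cC$. Hence $\{v=0\}$ has empty interior, and $v$ is a quadratic polynomial. As $v\ge0=v(0)$, we have $v\in\cP$.
\end{proof}

\subsection{Reduction}

All non-empty sublevel sets of a convex function have the same recession cone, so
\begin{equation}\label{eq:rec}
\cK=\{h: u(\cdot+h)\le u\}.
\end{equation}
In particular $u$ is invariant along the subspace $\cK\cap(-\cK)$. On its orthogonal complement $u$ solves \eqref{eq:op} for the operator $M\mapsto F(M\oplus0)$, which satisfies the same assumptions as $F$. Conversely, solutions of this problem extend trivially to $\R^N$. Parts (i) and (ii) of the Main Theorem will be proved in sections \ref{sec:rate} and \ref{sec:nodal}. Parts (iii) and (iv) then reduce to the following statement.

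\begin{mainstar}
Let $F\in C^1$ satisfy \eqref{eq:F}, let $p\in\cP$, and assume that either
\begin{enumerate}[(a)]
\item $\cN(p)=\{0\}$ and $\cK=\{0\}$, or
\item $\cN(p)=\R e^N$ and $\cK=[0,\infty)e^N$.
\end{enumerate}
Then there is exactly one orbit of non-polynomial global solutions with blow-down $p$ and recession cone $\cK$.
\end{mainstar}

In sections \ref{sec:diff}--\ref{sec:proof} we assume that $F\in C^1$.

\section{The equation for the difference of two solutions}\label{sec:diff}

If $u$ and $v$ are solutions, then $w=u-v$ satisfies almost everywhere
\begin{equation}\label{eq:lin}
A(x):D^2w=\chi_{\{u>0\}}-\chi_{\{v>0\}},\qquad A(x):=\int_0^1DF\big(tD^2u+(1-t)D^2v\big)\,dt .
\end{equation}
The right-hand side is non-negative where $w>0$ and non-positive where $w<0$. Hence $|w|$ is a Pucci subsolution, and so is $|w|\chi_D$ for each nodal domain $D$. In particular these functions obey the maximum principle.

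\begin{lem}[Compactness]\label{lem:comp}
Let $u_j,v_j$ be solutions converging to $p\in\cP$ locally uniformly in an open set $\Omega$, and let $A_j(x)$ be the corresponding matrices in \eqref{eq:lin}.
\begin{enumerate}[(i)]
\item Let $V_j\ge0$ be continuous and locally uniformly bounded, with $V_j\in W^{2,N}_{\rm loc}$ and $A_j:D^2V_j\ge0$ in $\{V_j>0\}$. Then $V(x):=\limsup_{j\to\infty,\,y\to x}V_j(y)$ is $A_p$-subharmonic.
\item Let $\delta_j>0$ be such that $w_j:=(u_j-v_j)/\delta_j$ is locally uniformly bounded. Let $Z$ be a closed null set such that, on each compact subset of $\Omega\setminus Z$, $u_j$ and $v_j$ are positive almost everywhere for large $j$; for example $Z=\cN(p)$. Then a subsequence of $w_j$ converges locally uniformly in $\Omega\setminus Z$ to an $A_p$-harmonic function $w$. If $Z$ lies in a subspace of codimension two, $w$ extends $A_p$-harmonically to $\Omega$. If $w=0$, the convergence is locally uniform in all of $\Omega$.
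\end{enumerate}
\end{lem}

\begin{proof}
By the Evans--Krylov theorem, $u_j,v_j\to p$ in $C^2_{\rm loc}(\Omega\setminus\cN(p))$. Thus $A_j\to A_p$ boundedly and almost everywhere.

(i) Suppose that a smooth $\varphi$ touches $V$ strictly from above at $x^0$ and that $A_p:D^2\varphi(x^0)<0$. Then $x^0$ is not a local minimum of $\varphi$, so $V(x^0)>0$. Choose a small ball $B$ around $x^0$ and $\eta>0$ such that $A_p:D^2\varphi<0$ and $\varphi>\eta$ in $B$, and $V<\varphi-2\eta$ on $\partial B$. For large $j$ the function $V_j-\varphi+\eta$ is negative on $\partial B$. Where it is positive we have $V_j>0$, and hence
\[
A_j:D^2(V_j-\varphi+\eta)\ge-(A_j:D^2\varphi)_+ .
\]
The right-hand side tends to $0$ in $L^N(B)$. The ABP estimate gives $V\le\varphi-\eta$ in $B$, a contradiction.

(ii) Away from $Z$ we have $A_j:D^2w_j=0$. The H\"older estimate gives compactness, and (i), applied locally to $C\pm w_j$, gives the equation for $w$. Subspaces of codimension two are removable for bounded harmonic functions. If $w=0$, then $w_j\to0$ in $L^1_{\rm loc}(\Omega)$, and we apply the local maximum principle to $|w_j|$.
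\end{proof}

\section{Rate of convergence to the blow-down}\label{sec:rate}

The next proposition, together with Lemma \ref{lem:thin} and a dilation, proves part (i) of the Main Theorem. The main point is that, because $u$ is convex, a quadratic correction to $p$ can always be absorbed into $\cP$.

\begin{prop}\label{prop:rate}
There are $\eps_0>0$ and $C$, depending only on $F$, with the following property. If $u$ is a global solution and $E(u,R)\le\eps_0$ for all $R\ge1$, then there is $p\in\cP$ such that
\[
|u(x)-p(x)|\le C(1+|x|)^{5/3}\quad\text{in }\R^N .
\]
\end{prop}

\begin{proof}
Let $\bar E(R):=\sup_{R'\ge R}E(u,R')$. We claim that, for suitable $\eps_0$ and $K>1$,
\begin{equation}\label{eq:claim}
\bar E(R)\le\tfrac12\sup_{1/K\le t\le1}t^{1/3}\bar E(tR)\quad\text{for all }R\ge K .
\end{equation}
Given \eqref{eq:claim}, the supremum of $R^{1/3}\bar E(R)$ over any interval $[1,T]$ is bounded by its supremum over $[1,K]$. Hence $E(u,R)\le K^{1/3}\eps_0R^{-1/3}$. The optimal polynomials at radii $R$ and $2R$ differ by at most $C(E(u,R)+E(u,2R))$, and summation over dyadic radii proves the proposition.

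\smallskip\noindent\textbf{Step 1.} \emph{Normalization.}
Suppose that \eqref{eq:claim} fails for sequences $\eps_j\to0$, $K_j\to\infty$ and solutions $u_j$ at radii $R_j$. Choose $R_j'\ge R_j$ with $\delta_j:=E(u_j,R_j')\ge\bar E(R_j)/2>0$, and dilate so that $R_j'=1$. Then $\delta_j\to0$ and
\[
E(u_j,1)=\delta_j,\qquad E(u_j,t)\le4\delta_j\max\{1,t^{-1/3}\}\quad\text{for }t\ge1/K_j .
\]
Let $p_j\in\cP$ be optimal at radius $1$. We may assume that $p_j\to p$. Comparing optimal polynomials at dyadic radii, we find for $w_j:=(u_j-p_j)/\delta_j$ that
\begin{equation}\label{eq:growth}
\sup_{B_t}|w_j|\le Ct^{5/3}\quad(1/K_j\le t\le1),\qquad \sup_{B_t}|w_j|\le Ct^2(1+\log t)\quad(t\ge1).
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The limit is a quadratic polynomial.}
Let $\mu_j$ be the second largest eigenvalue of $D^2p_j$, with $\mu_j=0$ if $N=1$. After passing to a subsequence there are two cases.

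Suppose that $\mu_j/\delta_j\to\infty$. On compact sets $\{u_j=0\}\subset\{p_j\le C\delta_j\}$, and along a subsequence these sets accumulate only on a subspace of codimension two. By Lemma \ref{lem:comp}, $w_j$ converges almost everywhere to an entire $A_p$-harmonic function $w$.

Suppose that $\mu_j\le C\delta_j$. Changing $p_j$ within $\cP$ by $O(\delta_j)$, which preserves \eqref{eq:growth}, we may assume that $p_j$ is a multiple of $(x\cdot\nu_j)^2$ with $|\nu_j|=1$. Then $w_j$ is convex in the directions orthogonal to $\nu_j$. Since $F$ is convex,
\[
\delta_jA_{p_j}:D^2w_j\le F(D^2u_j)-F(D^2p_j)\le0 .
\]
Put $n_j:=A_{p_j}\nu_j$. The matrix $A_{p_j}-n_j\otimes n_j/(n_j\cdot\nu_j)$ is non-negative and annihilates $\nu_j$. So $w_j$ is concave in the transversal direction $n_j$. Hence the $w_j$ are locally uniformly Lipschitz, and a subsequence converges locally uniformly to some $w$. This function is $A_p$-superharmonic and non-negative on the hyperplane $\cN(p)$. By Lemma \ref{lem:comp} it is $A_p$-harmonic outside $\cN(p)\cap\{w=0\}$.

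Change variables so that $A_p=I$. The odd part of $w$ with respect to $\cN(p)$ is harmonic, and the even part solves the thin obstacle problem. If the even part is not zero, its Almgren frequency is non-decreasing, and its limit at $0$ does not lie in $(3/2,2)$ \cite{ACS}. By \eqref{eq:growth} this limit is at least $5/3$, and the limit at infinity is at most $2$. So the even part is homogeneous of degree two, and such solutions are harmonic polynomials \cite[Lemma 1.3.4]{GP}.

In both cases $w$ is entire and $A_p$-harmonic. By \eqref{eq:growth} it is a homogeneous quadratic polynomial, possibly zero.

\smallskip\noindent\textbf{Step 3.} \emph{Absorbing the limit.}
Let $0\le\zeta\in C_c^\infty(\R^N)$ have integral one. By the convexity of $u_j$,
\[
0\le\int u_jD^2\zeta=D^2p_j+\delta_jD^2w+o(\delta_j).
\]
Since $F\in C^1$ and $A_p:D^2w=0$, we also have $F(D^2p_j+\delta_jD^2w)=1+o(\delta_j)$. After adding $o(\delta_j)|x|^2$ to $p_j+\delta_jw$ and multiplying by $1+o(\delta_j)$, we therefore obtain $\tilde p_j\in\cP$. Now $(u_j-\tilde p_j)/\delta_j\to0$ almost everywhere, and hence uniformly in $B_1$ by Lemma \ref{lem:comp}. This contradicts $E(u_j,1)=\delta_j$.
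\end{proof}

In particular, every global solution with blow-down $p\in\cP$ satisfies
\begin{equation}\label{eq:53}
u-p=O(|x|^{5/3})\quad\text{as }|x|\to\infty .
\end{equation}

\section{Nodal domains and the recession cone of $\cC$}\label{sec:nodal}

We use the following classical consequence of the monotonicity formula of \cite{ACF}, the inequality of \cite{FH}, and their version for several phases \cite{CTV}. Let $V_1,\dots,V_k$ be non-negative subharmonic functions in $\R^N$, none identically zero, with $V_iV_l=0$ for $i\ne l$. Then, for some $c>0$ and all large $t$,
\begin{equation}\label{eq:FH}
\prod_{i=1}^k\sup_{B_t}V_i\ge ct^{\kappa},\qquad\text{where }\kappa=2\text{ if }k=2,\quad\text{and}\quad\kappa=k^2/2\text{ if }N=2 .
\end{equation}

\begin{lem}\label{lem:nodal}
Let $u,v$ be global solutions with the same blow-down $p\in\cP$, and let $w:=u-v=O(|x|^\beta)$ at infinity.
\begin{enumerate}[(i)]
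\item If $\beta<1$, then $w$ does not change sign.
\item If $N=2$ and $\beta<2$, then $w$ has at most three nodal domains.
\end{enumerate}
\end{lem}

\begin{proof}
Otherwise there are nodal domains $D_1,\dots,D_k$, with $k=2$ in (i) and $k=4$ in (ii). In both cases we can fix $\sigma>0$ with $k\beta<\sigma<\kappa$. Let $S_i(R):=\sup_{B_R}|w|\chi_{D_i}$. The function $R^{-\sigma}\prod_iS_i(R)$ is eventually positive and tends to zero. Let $R_j$ maximize it on $[j,\infty)$, and put
\[
V_{i,j}(x):=(|w|\chi_{D_i})(R_jx)/S_i(R_j).
\]
For $t\ge1$ we have $\prod_i\sup_{B_t}V_{i,j}\le t^\sigma$, and each factor is at least one. Pass to a subsequence along which the hypographs converge. Thus there are upper semicontinuous $V_i$ such that $\limsup_jV_{i,j}(x^j)\le V_i(x)$ whenever $x^j\to x$, and $V_{i,j}(x^j)\to V_i(x)$ for some such sequence. The $V_i$ are not identically zero, they are $A_p$-subharmonic by Lemma \ref{lem:comp}(i), and $\prod_i\sup_{B_t}V_i\le t^\sigma$. This contradicts \eqref{eq:FH} once we show that $V_iV_l=0$ for $i\ne l$.

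Suppose that $V_i(x)>0$, and let $\eta>0$. For all small $r$, and $j$ large depending on $r$, the function $V_i(x)+\eta-V_{i,j}$ is a non-negative supersolution in $B_{2r}(x)$ whose infimum over $B_r(x)$ is at most $2\eta$. By the weak Harnack inequality it is at most $C\eta$ on two thirds of $B_r(x)$. If $\eta$ is small, $V_{i,j}$ is therefore positive on two thirds of $B_r(x)$. This cannot happen for two different indices.
\end{proof}

\begin{proof}[Proof of part {\rm(ii)} of the Main Theorem]
Clearly $\cK\subset\cN(p)$. Let $h\in\cN(p)$. The function $u-p$ is convex in the direction $h$, so \eqref{eq:53} gives $u(x+h)-u(x)=O(|x|^{2/3})$. By Lemma \ref{lem:nodal} and \eqref{eq:rec}, either $h\in\cK$ or $-h\in\cK$. If the closed convex cone $\cK$ is not all of $\cN(p)$, it lies in a half-space $\{h\in\cN(p):h\cdot e\ge0\}$. The corresponding open half-space does not meet $-\cK$, so it is contained in $\cK$.
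\end{proof}

\section{Existence and uniqueness of solutions with prescribed affine part}\label{sec:param}

In this section $p\in\cP$ is fixed and $D^2p$ has rank at least two. For an affine function $\ell=c+b\cdot x$ put $|\ell|:=(c^2+|b|^2)^{1/2}$. Let $\Pi$ be the $L^2(B_1)$-projection onto the affine functions, and define
\[
\Phi(u):=\Pi(u-p),\qquad \|w\|_R:=\sup_{B_R}\frac{|w(x)|}{(1+|x|)^{7/4}}\quad(1\le R\le\infty).
\]
For $R<\infty$ let $u_{R,\ell}$ be the solution in $B_R$ with boundary values $(p+\ell)_+$, and let $\cM_R^\eps$ be the set of those $u_{R,\ell}$ with $\|u_{R,\ell}-p\|_R\le\eps$. Let $\cM^\eps_\infty$ be the set of global solutions with $\|u-p\|_\infty\le\eps$.

\begin{lem}\label{lem:apriori}
There are $\eps>0$, $C_0$ and $R_0$ such that, for $R_0\le R\le\infty$,
\[
\|u-v\|_R\le C_0|\Phi(u)-\Phi(v)|\quad\text{for all }u,v\in\cM_R^\eps .
\]
\end{lem}

\begin{proof}
Otherwise there are $R_j\in[j,\infty]$ and $u_j\neq v_j$ in $\cM^{1/j}_{R_j}$ such that $w_j:=(u_j-v_j)/\|u_j-v_j\|_{R_j}$ satisfies $\Pi w_j\to0$. Choose $x^j\in B_{R_j}$ with $|w_j(x^j)|\ge\frac12(1+|x^j|)^{7/4}$. After passing to a subsequence we are in one of three cases. In each of them we use Lemma \ref{lem:comp}(ii) with $Z=\cN(p)$.

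\emph{The points $x^j$ stay bounded.} The limit of $w_j$ is entire and $A_p$-harmonic with subquadratic growth, so it is affine. Its projection vanishes, so it is zero. Thus $w_j\to0$ locally uniformly, contrary to the choice of $x^j$.

\emph{$\rho_j:=|x^j|\to\infty$ and $\rho_j/R_j\to0$.} The limit of $\rho_j^{-7/4}w_j(\rho_j\,\cdot)$ is entire, $A_p$-harmonic and bounded by $|x|^{7/4}$ everywhere. Hence it is zero, and we reach the same contradiction.

\emph{$R_j<\infty$ and $|x^j|\ge cR_j$.} The functions $W_j:=R_j^{-7/4}w_j(R_j\,\cdot)$ are uniformly bounded in $B_1$, and $\sup|W_j|$ is bounded below. There are affine functions $\ell_j$ with $|W_j(x)|\le|\ell_j(x)|$ on $\partial B_1$. On compact subsets of $\partial B_1\setminus\cN(p)$ we have $W_j=\ell_j$ for large $j$, because both rescaled solutions are positive there. So we may assume that $\ell_j\to\ell$. By the boundary H\"older estimate, the limit $W$ of $W_j$ attains the values $\ell$ on $\partial B_1\setminus\cN(p)$. As $W$ is bounded and $A_p$-harmonic in $B_1$, it equals $\ell$. The bound $|W|\le|x|^{7/4}$ forces $\ell=0$. The maximum principle now gives $\sup|W_j|\to0$, a contradiction.
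\end{proof}

We enlarge $C_0$ so that $\|\ell\|_\infty\le C_0|\ell|$ for all affine $\ell$, and put
\[
\cB:=\{\ell:|\ell|<\eps/C_0\},\qquad\cU:=\{u\in\cM^\eps_\infty:\Phi(u)\in\cB\}.
\]

\begin{prop}\label{prop:param}
With respect to $\|\cdot\|_\infty$, the set $\cU$ is an open neighborhood of $p$ in the set of global solutions with blow-down $p$. The map $\Phi:\cU\to\cB$ is a continuous bijection.
\end{prop}

\begin{proof}
Lemma \ref{lem:apriori} gives injectivity. With $v=p$ it also gives $\|u-p\|_\infty<\eps$ on $\cU$, so $\cU$ is open.

To prove surjectivity, let $R$ be large and finite. The map $\ell\mapsto u_{R,\ell}$ is continuous by the maximum principle, so $O:=\{\ell:\|u_{R,\ell}-p\|_R<\eps\}$ is open, and it contains $0$. For $\ell\in\overline O$ we have $u_{R,\ell}=p+\ell$ on the part of $\partial B_R$ where $p$ exceeds half its maximum. Hence $O$ is bounded and $\ell\mapsto u_{R,\ell}$ is injective on $\overline O$. By Lemma \ref{lem:apriori}, the map $\Psi(\ell):=\Phi(u_{R,\ell})$ is injective on $\overline O$, and $\Psi(\partial O)$ does not meet $\cB$. By invariance of domain, $\Psi(O)\cap\cB$ is open. It is also closed in $\cB$ and contains $0$, so it equals $\cB$.

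Thus for $\ell\in\cB$ and all large $R$ there is a solution $u$ in $B_R$ with $\Phi(u)=\ell$ and $\|u-p\|_R\le\eps$. A subsequential limit as $R\to\infty$ belongs to $\cU$ and is mapped to $\ell$.
\end{proof}

\section{Proof of Main Theorem* via open orbits}\label{sec:proof}

If $N=1$, we are in case (a). The solutions in question are then $p(\operatorname{dist}(x,I))$ for compact non-degenerate intervals $I$, and they form one orbit. Let $N\ge2$. Steps 1--3 treat the cases in which $D^2p$ has rank at least two. Steps 4 and 5 treat the remaining one, which is (b) with $N=2$.

\smallskip\noindent\textbf{Step 1.} \emph{Orbits are open.}
Let $u$ be a non-polynomial global solution with blow-down $p$ whose coincidence set contains no line. By \eqref{eq:53} and $5/3<7/4$, the map $g\mapsto g\cdot u$ is continuous with respect to $\|\cdot\|_\infty$, and
\[
\|(0,\rho)\cdot u-p\|_\infty\le C\rho^{1/3}\quad\text{for }\rho\le1 .
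\]
So $\{g:g\cdot u\in\cU\}$ is a non-empty open subset of $\R^{N+1}$.

The map $g\mapsto g\cdot u$ is also injective. Indeed, a non-trivial translation fixing $u$ would produce a line in $\cC$. An element $(y,\rho)$ with $\rho\ne1$ is a dilation about some point $x^0$, and if it fixed $u$, iteration would give $u=p(\cdot-x^0)$.

By Proposition \ref{prop:param} and invariance of domain, $\Phi(G\cdot u\cap\cU)$ is a non-empty open subset of $\cB$. Different orbits give disjoint sets. It is therefore enough to show that the solutions in $\cU$ described in Main Theorem* are mapped onto a non-empty connected subset of $\cB$.

\smallskip\noindent\textbf{Step 2.} \emph{Case {\rm(a)}.}
The polynomials in $\cU$ are exactly the functions $p+\ell\ge0$ with $\ell\in\cB$, and $\Phi(p+\ell)=\ell$. Every other element of $\cU$ has recession cone $\{0\}$. The image of these other elements is
\[
\{c+b\cdot x\in\cB:\ c<\max_x(-b\cdot x-p(x))\}.
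\]
This set contains the half-ball $\cB\cap\{c<0\}$, and each of its points can be joined to that half-ball by decreasing $c$. So it is non-empty and connected.

\smallskip\noindent\textbf{Step 3.} \emph{Case {\rm(b)} with $N\ge3$.}
The polynomials in $\cU$ are non-negative, so they do not depend on $x_N$. By part (ii) of the Main Theorem, all other $u\in\cU$ are monotone in $x_N$. The coefficient $b_N$ of $x_N$ in $\Phi(u)$ is a positive multiple of
\[
\int_{B_1}x_Nu=\tfrac12\int_{B_1}(1-|x|^2)\,\partial_Nu .
\]
Hence $b_N<0$ implies that $u$ is non-polynomial with recession cone $[0,\infty)e^N$.

Conversely, let $u\in\cU$ have this recession cone, so that $b_N\le0$. Put $u^*(x):=u(x',0)$, and suppose that $b_N=0$. Then $\partial_Nu=0$ in $B_1$, that is, $u=u^*$ there. We may assume that $\eps$ is so small that $u$ is positive somewhere in $B_1$. For small $t>0$ the function $u(\cdot-te^N)-u\ge0$ solves the homogeneous equation \eqref{eq:lin} in $\{u>0\}$ and vanishes at a point of that set. This set is connected, being the complement of a convex set that contains no line. By the strong maximum principle $\partial_Nu\equiv0$, a contradiction. The image in question is therefore the half-ball $\cB\cap\{b_N<0\}$.

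\smallskip\noindent\textbf{Step 4.} \emph{Case {\rm(b)} with $N=2$: uniqueness.}
Let $u$ be as in Main Theorem*, and put $m(t):=\min_{x_1}u(x_1,t)$. The minimum exists by \eqref{eq:53}. The function $m$ is convex, and it is touched from above at each point by a $C^1$ function. So $m\in C^1$, and $\nabla u=(0,m'(t))$ at a minimizer. Since $\cK=[0,\infty)e^2$, there is $t_0$ such that $m=0$ on $[t_0,\infty)$, while $m>0$ and $m'<0$ on $(-\infty,t_0)$. As $m(t)=O(|t|^{5/3})$, the positive continuous function $-(\sqrt m)'$ on $(-\infty,t_0)$ has infimum zero. Thus $\nabla\sqrt u$ takes the value $(0,-\tau)$ in $\{u>0\}$ for every small $\tau>0$.

Let $v$ be a second such solution. The range of $\nabla\sqrt v$ is unchanged by the action of $G$. After replacing $v$ by an equivalent solution, we therefore find a point $x^0$ with
\[
u(x^0)=v(x^0)>0,\qquad\nabla u(x^0)=\nabla v(x^0).
\]
Let $D$ be the component of $\{u>0\}\cap\{v>0\}$ containing $x^0$. In $D$ the function $w:=u-v$ solves $A(x):D^2w=0$. By \cite{BN}, $\partial_1w-i\partial_2w$ is locally a holomorphic function composed with a quasiconformal homeomorphism. So either $w\equiv0$ in $D$, or $x^0$ is an isolated critical point of negative index.

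In the second case the zero set of $w$ divides a neighborhood of $x^0$ into at least four sectors of alternating sign \cite{AM}. These lie in different nodal domains. Otherwise a Jordan curve through $x^0$, on which $w$ does not change sign, would enclose a nodal domain of the opposite sign, contrary to the maximum principle. But $w=O(|x|^{5/3})$, so Lemma \ref{lem:nodal}(ii) excludes four nodal domains.

Hence $u=v$ in $D$, and both functions vanish on $\partial D$. As $\{u>0\}$ and $\{v>0\}$ are connected, both equal $D$, and $u\equiv v$.

\smallskip\noindent\textbf{Step 5.} \emph{Case {\rm(b)} with $N=2$: existence.}
Choose positive definite $p_j\in\cP$ with $p_j\to p$. By Step 2 there are solutions $u_j$ with blow-down $p_j$ whose coincidence sets $\cC_j$ are compact with non-empty interior. Translate so that $0\in\cC_j\subset\{x_2\ge0\}$. Since $\partial\cC_j$ is $C^1$ and the elements of $\cP$ are even,
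\[
\liminf_{R\to0}E(u_j,R)\ge c_0:=\min_{q\in\cP}\sup_{B_1}q>0 .
\]
We may assume that $\eps_0<c_0$ in Proposition \ref{prop:rate}. Dilate so that $R=1$ is the largest radius with $E(u_j,R)=\eps_0$. Then $|u_j-p_j|\le C(1+|x|)^{5/3}$ uniformly in $j$.

A subsequential limit $u$ has blow-down $p$, and it satisfies $u(0)=0$ and $E(u,1)=\eps_0$. So it is not a polynomial, and $\cC$ has non-empty interior. Moreover $F(D^2u)=1$ in $\{x_2<0\}$, so $\cC\subset\{x_2\ge0\}$. By part (ii) of the Main Theorem its recession cone is $[0,\infty)e^2$.

This proves Main Theorem*, and with it the Main Theorem.\qed

\section{Failure of the classification for a Bellman operator}\label{sec:exotic}

We now prove Theorem \ref{thm:exotic}. Put $\alpha:=1/10$ and $s:=(1-\alpha)/2$, and use cylindrical coordinates $(r,\phi,z)$ with $z=x_3$. The operator $F$ is the maximum of $Me\cdot e+\alpha Me^\perp\cdot e^\perp+M_{33}$ over all orthonormal bases $e,e^\perp$ of the horizontal plane. So it satisfies \eqref{eq:F}, and for $r>0$
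\begin{equation}\label{eq:L}
F(D^2v)\ge Lv:=v_{rr}+\alpha\big(r^{-1}v_r+r^{-2}v_{\phi\phi}\big)+v_{zz},
\end{equation}
with equality if $v$ is axially symmetric and $v_{rr}\ge v_r/r$. For $p:=r^2/(2+2\alpha)$ we have $F(D^2p+M)=1+F(M)$. Let $S:=[0,\infty)e^3$.

\subsection{A paraboloid solution}

Let $T:=|x|-z$ and
\[
u_0(x):=\frac14\int_1^\infty\Big(\frac{r^2}t-2z-t\Big)_+t^{s-1}\,dt .
\]
The integrand is positive exactly for $t<T$. So $u_0$ vanishes exactly on the paraboloid $\{T\le1\}$, and outside it
\begin{equation}\label{eq:u0}
\frac{\partial_ru_0}r=\frac{1-T^{s-1}}{1+\alpha},\quad\partial_{rr}u_0-\frac{\partial_ru_0}r=\frac{r^2T^{s-2}}{2|x|},\quad\partial_zu_0=-\frac{T^s-1}{2s},\quad\partial_{zz}u_0=\frac{T^s}{2|x|}.
\end{equation}
Since $r^2/T+T=2|x|$, we obtain $F(D^2u_0)=Lu_0=1$ in $\{T>1\}$. Hence $u_0$ is a global solution. In $\{T>1\}$ it differs by an affine function from $p+q$, where
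\[
q:=-T^s\Big(\frac{2z+T}{2(1+\alpha)}+\frac z{2s}+\frac T{4(1+s)}\Big).
\]
The function $q$ is homogeneous of degree $1+s$, smooth outside $S$ and positive on the negative $z$-axis. It satisfies $q_{rr}>q_r/r$ for $r>0$.

\subsection{The linearized problem at infinity}

Let $\nu_m:=(s^2+\alpha m^2)^{1/2}$. The functions $r^{s\pm\nu_m}e^{im\phi}$ solve $Lw=0$. Since $\nu_2<1$, the solution
\[
Y:=r^\gamma\cos2\phi,\qquad 1<\gamma:=s+\nu_2<1+s,
\]
grows more slowly than $q$. It will produce the second global solution.

On axially symmetric functions, $L=r^{-\alpha}\operatorname{div}(r^\alpha\nabla\,\cdot)$ in the $(z,r)$ half-plane. Consider the corresponding angular problem
\begin{equation}\label{eq:SL}
-(\sin^\alpha\theta\,f')'=\beta(\beta+\alpha)\sin^\alpha\theta\,f\quad\text{on }(0,\pi),
\end{equation}
with the Dirichlet condition at $0$ and the natural condition at $\pi$. Its exponents $\beta>0$ form a discrete set. Fix $b\in(\gamma,1+s)$ different from these exponents and from all $s+\nu_m$.

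\begin{lem}\label{lem:exotic}
Let $u_j$ be solutions in $B_{R_j}$, $R_j\le\infty$, with $|u_j-u_0|\le(1+|x|)^b$. Let $\rho_j\to\infty$ with $\rho_j/R_j\to0$. Then
\[
w_j:=\rho_j^{-b}(u_j-u_0)(\rho_j\,\cdot)\to0\quad\text{locally uniformly in }\R^3,
\]
and $u_j(\rho_je^3)=0$ for large $j$.
\end{lem}

\begin{proof}
It suffices to argue along a subsequence. Put $U_j:=\rho_j^{-2}u_0(\rho_j\,\cdot)$, $\mu_j:=\rho_j^{s-1}$ and $\delta_j:=\rho_j^{b-2}=o(\mu_j)$. Then $\tilde u_j:=U_j+\delta_jw_j$ is a solution.

\smallskip\noindent\textbf{Step 1.} \emph{Away from $S$.}
On compact subsets of $\R^3\setminus S$ both $U_j$ and $\tilde u_j$ equal $p+\mu_j(q+o(1))$, so they are positive. By the H\"older estimate, $w_j$ converges there to a function $w$ with $|w|\le|x|^b$. The functions $(U_j-p)/\mu_j$ and $(\tilde u_j-p)/\mu_j$ solve $F(D^2v)=0$, so by the Evans--Krylov theorem they converge to $q$ in $C^2_{\rm loc}$. For $r>0$ the operator $F$ is smooth near $D^2q$, and its linearization there is $L$. Hence $Lw=0$ for $r>0$.

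\smallskip\noindent\textbf{Step 2.} \emph{The positive axis.}
Let $z_0>0$ and $Q:=\{r<z_0/2,\ |z-z_0|<z_0/2\}$. For constants $K,K'>0$ put $\tau_j:=2sK'\delta_j/\mu_j\to0$ and
\[
v_j^\pm(x):=(1\mp2K\delta_j)\,U_j(x\mp\tau_je^3)\pm K\delta_j(z-z_0)^2 .
\]
For large $j$ we have $v_j^+\ge0$ and $F(D^2v_j^+)\le1$, while $F(D^2v_j^-)=1$ where $v_j^->0$. So these are a supersolution and a subsolution of \eqref{eq:op}. By \eqref{eq:u0},
\[
(v_j^\pm-U_j)/\delta_j\to\pm\big(K(z-z_0)^2+K'T^s-2Kp\big)\quad\text{uniformly in }Q .
\]
In $Q$ we have $T^s\ge cr^2$. Choosing first $K$ and then $K'$ large, we get $v_j^-\le\tilde u_j\le v_j^+$ on $\partial Q$, and hence in $Q$. Thus $\tilde u_j(z_0e^3)=0$ for large $j$, and
\[
|w_j|\le K(z-z_0)^2+K'T^s+o(1)\quad\text{in }Q .
\]
Near the origin $|w_j|\le(\rho_j^{-1}+|x|)^b$. So $w$ extends continuously by zero to $S$, and $w_j\to w$ locally uniformly in $\R^3$.

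\smallskip\noindent\textbf{Step 3.} \emph{The negative axis.}
Let $z_0<0$ and $\varphi\in C^2(\R)$. We claim that at $z_0e^3$ the function $w$ cannot be touched from above by $\varphi(z)-r$, nor from below by $\varphi(z)+r$.

In the first case $\psi:=\varphi(z)+(z-z_0)^2-r/2$ touches strictly. So $w_j-\psi$ has local maxima at points $x^j\to z_0e^3$. These are off the axis, because $w_j\in C^1$. The equality case of \eqref{eq:L} gives, at $x^j$,
\[
1=F(D^2\tilde u_j)\le F\big(D^2(U_j+\delta_j\psi)\big)=1+\delta_j\Big(\varphi''+2-\frac\alpha{2r}\Big)<1 ,
\]
a contradiction. The second case is symmetric and uses only $F\ge L$.

\smallskip\noindent\textbf{Step 4.} \emph{The limit is axially symmetric.}
For $m\ne0$, the coefficient $w_m(r,z)$ of $e^{im\phi}$ in $w$ solves
\begin{equation}\label{eq:mode}
\partial_{rr}w_m+\alpha r^{-1}\partial_rw_m-\alpha m^2r^{-2}w_m+\partial_{zz}w_m=0 ,
\end{equation}
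and $|w_m|+r|\partial_rw_m|\le C|x|^b$. Take the Fourier transform in $z$, in the sense of tempered distributions. For frequencies $\xi\ne0$ the resulting equation has the fundamental system $r^sI_{\nu_m}(|\xi|r)$, $r^sK_{\nu_m}(|\xi|r)$, formed with modified Bessel functions. The Wronskians of $\hat w_m$ with these, multiplied by $r^\alpha$, do not depend on $r$. The first is $O(r^{\nu_m-s})$ as $r\to0$, and the second decays exponentially as $r\to\infty$. So both vanish, and $\hat w_m$ is supported at $\xi=0$.

Since $b<2$, it follows that $w_m$ is affine in $z$. By \eqref{eq:mode} and boundedness near $r=0$, we get $w_m=(c_1+c_2z)r^{s+\nu_m}$. As $s+\nu_m\ge1$ and $s+\nu_m\neq b$, the bound $|w_m|\le|x|^b$ forces $c_1=c_2=0$.

\smallskip\noindent\textbf{Step 5.} \emph{The limit vanishes.}
Regard $w$ as a function on the $(z,r)$-plane, even in $r$. Take a closed disc centered on the negative axis and disjoint from $S$. Let $h$ be the weak solution of $\operatorname{div}(|r|^\alpha\nabla h)=0$ in this disc with boundary values $w$. It is even in $r$, continuous up to the boundary, and smooth inside \cite{FKS,STV}.

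Let $\eta>0$. The function $w-h+\eta|r|^{1-\alpha}$ solves the equation for $r\ne0$. By Step 3 it has no interior maximum on the axis, since $h(z,r)-\eta|r|^{1-\alpha}\le h(z,0)-|r|$ for small $|r|$. So its maximum is attained on the boundary, and letting $\eta\to0$ gives $w\le h$. In the same way $w\ge h$.

Thus $w$ is a weak solution outside $S$ which vanishes continuously on $S$. By Caccioppoli's inequality for $(|w|-\eta)_+$, it has locally finite weighted energy. Expand it in the eigenfunctions of \eqref{eq:SL}. Each coefficient is a combination of $|x|^\beta$ and $|x|^{-\alpha-\beta}$ bounded by $C|x|^b$, so it is zero. Hence $w=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exotic}}

For large $R$ and $(t,\sigma)\in[0,2]\times[-1,1]$, let $u$ be the solution in $B_R$ with boundary values
\[
\big(u_0+tR^b(\sigma+Y(x/R))\big)_+ .
\]
It is even in $x_1$ and $x_2$ and depends continuously on $(t,\sigma)$. Consider
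\[
f_1:=u(-e^3)-u_0(-e^3),\qquad f_2:=\max_{\overline{B_R}}\frac{|u-u_0|}{(1+|x|)^b}-1 .
\]
By comparison, $f_1\ge0$ for $\sigma=1$ and $f_1\le0$ for $\sigma=-1$. We have $f_2<0$ for $t=0$, and the boundary values on the equator show that $f_2>0$ for $t=2$. By the Poincar\'e--Miranda theorem, $f_1$ and $f_2$ have a common zero. Take $R_j\to\infty$, let $u_j$ be the solutions for such zeros $(t_j,\sigma_j)$, and let $x^j$ realize the maximum in $f_2$.

We claim that the points $x^j$ stay bounded. Lemma \ref{lem:exotic} excludes a subsequence with $|x^j|\to\infty$ and $|x^j|/R_j\to0$. Suppose that $|x^j|\ge cR_j$ and $(t_j,\sigma_j)\to(t,\sigma)$. As in Step 1 of the lemma, $w_j:=R_j^{-b}(u_j-u_0)(R_j\,\cdot)$ converges along a subsequence in $B_1\cap\{r>0\}$ to a solution of $Lw=0$ with $|w|\le|x|^b$. By the boundary H\"older estimate, $w=t(\sigma+Y)$ on $\partial B_1\cap\{r>0\}$.

The coefficient of $\cos2\phi$ in $w-tY$ is then a bounded solution of \eqref{eq:mode} with $m=2$ in the half-disc, vanishing on the open arc. Comparison with $\pm\eta r^{s-\nu_2}$, which blows up on the axis, shows that it is zero. So the coefficient of $\cos2\phi$ in $w$ is $tr^\gamma$. Since $\gamma<b$, the bound $|w|\le|x|^b$ forces $t=0$. But then $\sup|w_j|\le2t_j\to0$ by the maximum principle, contrary to $|x^j|\ge cR_j$. This proves the claim.

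A subsequence of $u_j$ therefore converges to a global solution $u$, even in $x_1$ and $x_2$, with
\[
u\not\equiv u_0,\qquad u(-e^3)=u_0(-e^3),\qquad|u-u_0|\le(1+|x|)^b .
\]
Its blow-down is $p$. It is asymptotic to $q$ along the negative axis, so it is not a polynomial. By Lemma \ref{lem:exotic} it vanishes far out on the positive axis. Hence its coincidence set has non-empty interior and recession cone $S$.

Finally, suppose that $u=(y,\rho)\cdot u_0$. The symmetry of $u$ gives $y_1=y_2=0$, and the growth along the negative axis gives $\rho=1$. Since $u_0(-e^3)>0$ and $\partial_zu_0<0$ in $\{u_0>0\}$, the identity $u(-e^3)=u_0(-e^3)$ gives $y_3=0$. So $u\equiv u_0$, a contradiction.\qed

\appendix

\section{The Laplacian: ellipsoids and paraboloids}\label{app}

Let $F=\tr$. To recover the theorem of \cite{EFW} it suffices, by the Main Theorem, to realize each pair $(p,\cK)$ by a quadric. This is classical. For $a_1,\dots,a_n>0$ let $\omega(t):=\prod_ia_i(a_i^2+t)^{-1/2}$, and let
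\[
h(x,t):=\sum_{i=1}^n\frac{x_i^2}{a_i^2+t}-1\qquad\text{or}\qquad h(x,t):=\sum_{i=1}^n\frac{x_i^2}{a_i^2+t}-2x_{n+1}-t .
\]
In both cases $|\nabla_xh|^2=-4\partial_th$ and $\omega\,\Delta_xh=-4\omega'$. Put $u:=\frac14\int_0^\infty h_+\omega\,dt$. If $h(x,0)>0$ and $T$ is the zero of $h(x,\cdot)$, then
\[
\Delta u(x)=-\int_0^T\omega'\,dt+\omega(T)=1 .
\]
So $u$ is a global solution. Its coincidence set $\{h(\cdot,0)\le0\}$ is an ellipsoid, a paraboloid, or a cylinder over one of these. In both cases its blow-down is
\[
\frac14\sum_{i=1}^nx_i^2\int_0^\infty\frac{\omega(t)}{a_i^2+t}\,dt .
\]
Every positive definite diagonal form in $n$ variables with Laplacian one arises in this way. This is elementary for $n\le2$ and is proved in \cite[proof of (5.4)]{DF} for $n\ge3$. After a rotation, all pairs $(p,\cK)$ are obtained.

\begin{thebibliography}{99}

\bibitem{AM} G.~Alessandrini and R.~Magnanini. The index of isolated critical points and solutions of elliptic equations in the plane. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} 19 (1992).

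\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli and A.~Friedman. Variational problems with two phases and their free boundaries. \emph{Trans. Amer. Math. Soc.} 282 (1984).

\bibitem{ACS} I.~Athanasopoulos, L.~A. Caffarelli and S.~Salsa. The structure of the free boundary for lower dimensional obstacle problems. \emph{Amer. J. Math.} 130 (2008).

\bibitem{BN} L.~Bers and L.~Nirenberg. On a representation theorem for linear elliptic systems with discontinuous coefficients and its applications. In \emph{Convegno Internazionale sulle Equazioni Lineari alle Derivate Parziali}, Cremonese, Rome, 1955.

\bibitem{C77} L.~A. Caffarelli. The regularity of free boundaries in higher dimensions. \emph{Acta Math.} 139 (1977).

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e. \emph{Fully nonlinear elliptic equations}. Amer. Math. Soc., 1995.

\bibitem{CHS} L.~A. Caffarelli, R.~Hardt and L.~Simon. Minimal surfaces with isolated singularities. \emph{Manuscripta Math.} 48 (1984).

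\bibitem{CTV} M.~Conti, S.~Terracini and G.~Verzini. An optimal partition problem related to nonlinear eigenvalues. \emph{J. Funct. Anal.} 198 (2003).

\bibitem{DF} E.~DiBenedetto and A.~Friedman. Bubble growth in porous media. \emph{Indiana Univ. Math. J.} 35 (1986).

\bibitem{Dive} P.~Dive. Attraction des ellipso\"{\i}des homog\`enes et r\'eciproques d'un th\'eor\`eme de Newton. \emph{Bull. Soc. Math. France} 59 (1931).

\bibitem{EFW} S.~Eberle, A.~Figalli and G.~S. Weiss. Complete classification of global solutions to the obstacle problem. \emph{Ann. of Math. (2)} 201 (2025).

\bibitem{ESWS} S.~Eberle, A.~Salib, G.~S. Weiss and H.~Shahgholian. ACF almost monotonicity at infinity with applications to perturbed global solutions. arXiv:2606.31770.

\bibitem{ESW} S.~Eberle, H.~Shahgholian and G.~S. Weiss. On global solutions of the obstacle problem. \emph{Duke Math. J.} 172 (2023).

\bibitem{EY} S.~Eberle and H.~Yu. Solutions to the nonlinear obstacle problem with compact contact sets. \emph{J. Funct. Anal.} (2024).

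\bibitem{FKS} E.~B. Fabes, C.~E. Kenig and R.~P. Serapioni. The local regularity of solutions of degenerate elliptic equations. \emph{Comm. Partial Differential Equations} 7 (1982).

\bibitem{FS} A.~Figalli and H.~Shahgholian. A general class of free boundary problems for fully nonlinear elliptic equations. \emph{Arch. Ration. Mech. Anal.} 213 (2014).

\bibitem{FH} S.~Friedland and W.~K. Hayman. Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions. \emph{Comment. Math. Helv.} 51 (1976).

\bibitem{FrS} A.~Friedman and M.~Sakai. A characterization of null quadrature domains in $\R^N$. \emph{Indiana Univ. Math. J.} 35 (1986).

\bibitem{GP} N.~Garofalo and A.~Petrosyan. Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem. \emph{Invent. Math.} 177 (2009).

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.

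\bibitem{Lee} K.-A. Lee. \emph{Obstacle problems for the fully nonlinear elliptic operators}. Ph.D. thesis, New York University, 1998.

\bibitem{Sakai} M.~Sakai. Null quadrature domains. \emph{J. Analyse Math.} 40 (1981).

\bibitem{SY} O.~Savin and H.~Yu. Regularity of the singular set in the fully nonlinear obstacle problem. \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{STV} Y.~Sire, S.~Terracini and S.~Vita. Liouville type theorems and regularity of solutions to degenerate or singular problems part I: even solutions. \emph{Comm. Partial Differential Equations} 46 (2021).

\end{thebibliography}
\end{document}
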